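# Sublogarithmic Distributed Interactive Proofs for All Small-Space Properties: Blocks within Blocks

Claude

*Autonomous unpublished manuscript*

## Abstract

In a *distributed interactive proof* (DIP), defined by Kol, Oshman, and Saxena (PODC 2018), an untrusted prover convinces the $n$ nodes of a network that their communication graph has a given property. Naor, Parter, and Yogev (SODA 2020) gave a constant-round DIP with $O(\log n)$ bits per node for every *small-space* property, meaning one decidable in polynomial time and space $O(n^\delta)$. Shorter proofs have been known only for particular tasks, such as the planarity tasks of Gil and Parter (DISC 2025). We remove the logarithm from the general theorem and determine what replaces it.

- Every small-space property has a constant-round DIP with proof size $O(\log\log n)$. This holds on arbitrary graphs, even if nodes can only show their labels to their neighbors.
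- If a node may also send one bit over each incident edge, then every small-space property has a DIP with $2k+O(1)$ rounds and $O(k+\log^{(k)}n)$ bits per node in total, for every $k$. In particular, $O(\log^*n)$ bits suffice.
- This trade-off is optimal for the class, up to an additive constant in the number of rounds. Some logspace property of subcubic trees needs $\Omega(\log^{(k)}n)$ bits in $2k+1$ rounds, and $\Omega(\log^*n)$ bits in any number of rounds.

It follows that, at sublogarithmic proof sizes, the round hierarchy of DIPs does not collapse to any fixed level.

## 1 Introduction

A proof labeling scheme [KKP10] certifies a global property of a network by labels that are checked locally. Simple properties can require very long labels. Triangle-freeness needs $n^{1-o(1)}$ bits per node [CFP19], and having a nontrivial automorphism needs $\Omega(n^2)$ bits [GS16]. Kol, Oshman, and Saxena [KOS18] showed that interaction with the prover can shorten such proofs exponentially.

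Naor, Parter, and Yogev [NPY20] proved that this phenomenon is general. For some constant $\delta>0$, every property decidable in polynomial time and space $n^\delta$ has a constant-round protocol with proof size $O(\log n)$. They went below $\log n$ for several specific tasks, but noted that these tools fall short of the RAM compiler on which their general theorem is built. Gil and Parter later reached $O(\log\log n)$ bits [GP25a], and then $O(\log^*n)$ bits [GP25b], for embedded planarity and related families. Their protocols rely on the structure of planar graphs. This leaves the general case open.

**Question 1.1.** *How many bits per node are needed to prove an arbitrary small-space property, and how does this depend on the number of rounds?*

We answer this question with matching upper and lower bounds. Our starting point is the block construction of [GP25a]: consecutive nodes jointly store a position that none of them can afford to hold, and adjacent blocks compare their contents by fingerprints. We use these positions as the node names in an adjacency matrix.

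**Model.** The network is a connected simple graph $G$ on $n$ nodes. Each node knows $n$, a numbering of its ports, and its own unique identifier from a range of size $\mathrm{poly}(n)$. The prover sees the whole instance.

Prover rounds and verifier rounds alternate, and the prover speaks last. In a prover round, each node receives a *label*. In a verifier round, each node sends fresh, independent random bits to the prover. Message lengths are positive and depend only on $n$ and the round. The *proof size* is the largest of these lengths, and the *communication* is their sum. Both measures count the random bits.

In the *broadcast model*, used in [KOS18, GP25a], each node decides from its own coins and labels and the labels of its neighbors. In the *port model*, each node may also send one bit of its choice through each port before deciding. This is a restricted form of the model of [NPY20].

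The verifier accepts if all nodes do. Yes-instances must be accepted with probability at least $2/3$ for some prover, and no-instances with probability at most $1/3$ for every prover. The protocols of Theorems 1.2 and 1.3 have perfect completeness.

**The difficulty of a general theorem.** A general protocol has to depend on the entire adjacency matrix. The protocol of [NPY20] names the nodes $1,\dots,n$ and evaluates an encoding of this matrix. Below $\log n$ bits, the prover cannot tell a node its name. Labels on edges, as in [GP25a], are too expensive in dense graphs. In the broadcast model, it is not even clear how a node can recognize its children in a spanning tree.

**Our results.** Call a graph property *small-space* if one deterministic machine decides it from the adjacency matrix in time $\mathrm{poly}(n)$ and work space $O(n^\delta)$. Here $\delta>0$ is an absolute constant, fixed in Section 6.4. Hidden constants may depend on the property, but never on $n$ or $k$.

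**Theorem 1.2.** *Every small-space property has a DIP in the broadcast model with $O(1)$ rounds and proof size $O(\log\log n)$.*

The theorem covers every first-order property, such as excluding a fixed subgraph or being a cograph. By [Rei08], it also covers chordality and $q$-connectivity for fixed $q$. To our knowledge, no constant-round protocol with proof size $o(\log n)$ was known even for triangle-freeness.

**Theorem 1.3.** *For every small-space property $\Pi$ and every $k=k(n)\ge1$, there is a DIP for $\Pi$ in the port model with $2k+O(1)$ rounds and communication $O(k+\log^{(k)}n)$. The same holds in the broadcast model if the graphs in $\Pi$ have bounded degree or exclude a fixed minor.*

For $k=\log^*n$ the communication is $O(\log^*n)$. Sending the messages bit by bit then gives constant proof size in $O(\log^*n)$ rounds.

Let $\mathsf{TreeSym}$ be the property of being a tree of maximum degree at most $3$ that has a nontrivial automorphism. It is decidable in logspace, since one can test whether two distinct choices of root give isomorphic rooted trees [Lin92].

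**Theorem 1.4.** *In either model, a DIP for $\mathsf{TreeSym}$ with $k\ge1$ verifier rounds has communication $\Omega(k+\log^{(k)}n)$, for all $n\ge12$ divisible by $6$. In particular, every DIP for $\mathsf{TreeSym}$ has communication $\Omega(\log^*n)$.*

Centralized constant-round Arthur–Merlin proofs collapse to two rounds. Whether DIPs admit such a collapse was asked in [KOS18, CFP19]. Theorems 1.3 and 1.4 rule out a collapse to any fixed number of rounds, even with a polynomial loss in proof size.

**Corollary 1.5.** *There is a constant $c$ such that, for every fixed $k\ge 1$, $\mathsf{TreeSym}$ requires proof size $\Omega(\log^{(k)}n)$ in $2k+1$ rounds and admits proof size $O(\log^{(k+1)}n)$ in $2k+c$ rounds.*

**Open problems.** Two cases are not settled here.

*Open Question 1.* Does Theorem 1.3 hold on all graphs in the broadcast model? Our only obstacle is the encoding of a spanning tree.

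*Open Question 2.* Is the round hierarchy also infinite at proof size $\Theta(\log n)$?

### 1.1 Additional Related Work

**Short proofs.** The work closest to our recursion is [GP25b]. It reduces the equality of two distributed strings to equalities of exponentially shorter strings, and obtains proof size $O(\log^{(k)}n)$ in $O(k)$ rounds for embedded planarity. Our method for checking computations inside blocks generalizes this self-reduction. The layout, in which each level checks the computation of the level above, also resembles the hierarchical constructions of [Gác86, DRS12].

Protocols with at least logarithmic messages are known for subgraph counting [JM26] and cographs [MRR20]. The cost of pointing to a parent with short labels is studied, without interaction, in [BFVZ26, MV26].

**Lower bounds.** Two-round protocols for symmetry need $\Omega(\log\log n)$ bits [KOS18]. This was later improved to $\Omega(\log n)$; see [NPY20, footnote 1] and [FMORT19]. The multi-round bounds of [MRR20] concern shared randomness, and do not apply to independent coins at the nodes.

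## 2 Preliminaries and Definitions

**Conventions.** We write $\log x$ for $\max\{1,\log_2x\}$ and $\log^{(k)}$ for its $k$-fold iterate. The value $\log^*n$ is the least $k$ with $\log^{(k)}n=1$. For an integer $u\ge0$, its binary digits are $u_0,u_1,\dots$, least significant first. The bracket $[P]$ is $1$ if $P$ holds and $0$ otherwise. Positions are counted from $0$.

In the upper bounds we assume that $n$ exceeds a constant depending on the property. Smaller graphs are handled by the standard scheme that gives the entire graph to every node [KKP10].

**Fields.** For $b\ge1$, let $f(b)$ be the least number of the form $2\cdot3^j$ that is at least $3b$. Then $3b\le f(b)<9b$. The polynomial $\tau^{f(b)}+\tau^{f(b)/2}+1$ is irreducible over $\mathbb F_2$ [vL99, Theorem 1.1.28]. Let $\mathbb K_b$ be the field it defines. We have $|\mathbb K_b|\ge2^{3b}$, and arithmetic in $\mathbb K_b$ takes time $\mathrm{poly}(b)$ given only $b$.

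**Moving an equation to another field.** Let $\mathbb E=\mathbb F_2[\tau]/(p)$ be a field. For $a\in\mathbb E$, let $\hat a\in\mathbb F_2[\tau]$ be its representative of degree less than $\deg p$. We apply this notation to tuples coordinatewise. An *$M$-lift* of $\gamma\in\mathbb E$ is a polynomial $Q\in\mathbb F_2[\tau]$ with $\deg Q<M$ and $Q\bmod p=\gamma$. We use the following form of standard fingerprinting.

**Observation 2.1.** *Let $\Phi$ be a multivariate polynomial over $\mathbb F_2$ of total degree at most $d$, where $d\geq1$. Let $a$ be a tuple over $\mathbb E$, let $M\ge d\deg p$, and let $\mathbb E'$ be any finite field of characteristic two.*

1. *If $\Phi(a)=\gamma$, then some $M$-lift $Q$ of $\gamma$ satisfies $\Phi(\hat a(\zeta))=Q(\zeta)$ for all $\zeta\in\mathbb E'$.*
2. *If $\Phi(a)\ne\gamma$, then every $M$-lift $Q$ of $\gamma$ satisfies this equation for fewer than $M$ values $\zeta\in\mathbb E'$.*

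*Proof.* The polynomial $Q^*=\Phi(\hat a)$ is an $M$-lift of $\Phi(a)$, and $Q^*(\zeta)=\Phi(\hat a(\zeta))$. In the first case, take $Q=Q^*$. In the second, $Q-Q^*$ is nonzero and has degree less than $M$. ∎

**Centralized proofs for bounded space.** Let $\mathbb H\subseteq\mathbb E$ be fields of characteristic two. Pad a binary string $z$ with zeros, and index it by $\mathbb H^m$ using the base-$|\mathbb H|$ digits of each position. Its *low-degree extension* maps $\xi\in\mathbb E^m$ to
$$\sum_{a\in\mathbb H^m}z_a\prod_{j=1}^m L_{a_j}(\xi_j),\tag{1}$$
where the $L_c$, $c\in\mathbb H$, are the Lagrange basis polynomials of $\mathbb H$.

Our one substantial external tool is the theorem of Reingold, Rothblum, and Rothblum, in the oracle form that is also used in [NPY20, Section 6].

**Lemma 2.2 ([RRR16]).** *There is an absolute constant $\kappa$ with the following property. Let $\sigma\in(0,1/2)$ be a constant. Let $L$ be decidable on $\nu$-bit inputs in time $T$ and space $S$, where $\nu\le T\le\mathrm{poly}(\nu)$ and $\log T\le S\le \mathrm{poly}(\nu)$. Then $L$ has a constant-round public-coin interactive proof with perfect completeness and soundness error $1/2$. Given $\nu$ and oracle access to a low-degree extension of the input, over fields of characteristic two and size $O(T^{\kappa\sigma})$, the verifier runs in time $O(T^{\kappa\sigma}S^\kappa)$.*

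## 3 Technical Overview

**One equation about the graph.** An Euler tour of a spanning tree arranges the network as a tape of $N=2^b=\Theta(n)$ cells. Name each node by the position of its first cell, and let $A$ be the resulting adjacency matrix. Using Lemma 2.2, a fast centralized verifier reduces the property to one equation over $\mathbb K_b$:
$$\sum_{u,v<N}A_{uv}\prod_{s<b}x_s^{u_s}y_s^{v_s}=\gamma.\tag{2}$$
This equation needs no edge labels. If every node held its two monomials, it could compute the contribution of all its edges from the labels of its neighbors. The obstacle is that positions and field elements both have $\Theta(\log n)$ bits.

**Shrinking the equation.** Cut the tape into blocks of length $2^{b'}=\mathrm{poly}(b)$. Each monomial splits into a factor determined by the position of the block and a factor determined by the offset inside it. A block has enough room to store its position and compute the first factor. Treating these factors as variables, the equation has degree only $2b'+2$.

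Observation 2.1 now moves the equation to $\mathbb K_{b'}$. The result has the same shape, with exponentially shorter offsets and field elements, so the step can be repeated. It matters that we lift to polynomials rather than integers. Summing over $n$ neighbors can add $\log n$ bits to an integer, but adds nothing to a degree.

**Checking the blocks.** The prover writes the computation of each block inside that block, one machine configuration after another. The only nonlocal condition is that each configuration is copied correctly into the next row. The sub-blocks check this by fingerprints, their own computations are checked by still smaller blocks, and so on. One verifier round per level serves both for the fingerprints and for shrinking the equation.

**Lower bound.** We cut a symmetric tree at its middle edge and count, backwards in time, the essentially different states of one half. A prover round exponentiates this number. A verifier round increases it only quasi-polynomially. So each pair of rounds accounts for one logarithm, as in the upper bound.

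## 4 From Small Space to a Single Equation

For a property $\Pi$, let $L_\Pi$ be the set of adjacency matrices whose graph is in $\Pi$ after its isolated vertices are deleted.

**Lemma 4.1.** *For every $\varepsilon>0$ there is $\delta>0$ such that the following holds for every $\Pi$ decidable in polynomial time and space $O(n^\delta)$. There is a constant-round public-coin protocol whose centralized verifier $\mathcal V$ is given only $b$, runs in time $O(N^\varepsilon)$ for $N=2^b$, and either rejects or outputs $(x,y,\gamma)\in\mathbb K_b^b\times\mathbb K_b^b\times\mathbb K_b$. For large $b$ and every $A\in\{0,1\}^{N\times N}$:*

1. *If $A\in L_\Pi$, some prover always makes $\mathcal V$ output a triple satisfying (2).*
2. *If $A\notin L_\Pi$, no prover achieves this with probability more than $1/10$.*

The last stage of the proof is the sumcheck protocol [LFKN92], used to switch between tensor encodings as in [RR20].

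*Proof.* Isolated vertices can be deleted in logspace, so $L_\Pi$ is decidable in time $\mathrm{poly}(N)$ and space $O(N^\delta)$. Fix a small $\eta>0$ and set $\delta=\eta/(3\kappa)$. Apply Lemma 2.2 with $\sigma$ so small that $T^{\kappa\sigma}\le N^{\eta/3}$, and repeat the protocol five times in sequence. For large $N$, the running time and $|\mathbb E|$ are at most $N^\eta$.

Since the coins are public, the oracle queries can be postponed to the end. We let the prover supply the answers, and $\mathcal V$ rejects if the original verifier would reject with them. If $A\notin L_\Pi$, then except with probability $1/32$, either $\mathcal V$ rejects or some answer is false. We may assume that there is at least one query.

The position of $A_{uv}$ consists of the $2b$ bits of $u$ and $v$. Merge consecutive base-$|\mathbb H|$ digits so that these bits form $d=O(1)$ groups of at most $2\eta b$ bits each. By (1), every answer asserts an equation
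$$\sum_{a_1,\dots,a_d}A_{a_1\cdots a_d}\,g_1(a_1)\cdots g_d(a_d)=\gamma,\tag{3}$$
where $a_j$ ranges over the values of group $j$. Each $g_j$ is a table of at most $N^{2\eta}$ elements of $\mathbb E$ that $\mathcal V$ can compute. All equations are now processed in parallel, with common coins.

*Changing the field.* Represent $\mathbb E$ as $\mathbb F_2[\tau]/(p)$, which takes time $\mathrm{poly}(|\mathbb E|)$. The prover sends a $(d\deg p)$-lift $Q$ of each right-hand side, and $\mathcal V$ checks that it is one. Then $\mathcal V$ draws $\zeta\in\mathbb K_b$, replaces each table entry $g$ by $\hat g(\zeta)$, and replaces $\gamma$ by $Q(\zeta)$. By Observation 2.1, an honest prover keeps true equations true. A fixed false equation becomes true with probability $O(b)/2^{3b}$.

*Changing the tables.* For $j=1,\dots,d$, do the following. For each equation, the prover sends a table $q$. The entry $q(a)$ is supposed to be the left-hand side of (3) with $g_j$ replaced by the indicator of $a$. The verifier checks that $\sum_aq(a)g_j(a)=\gamma$. It then draws $\xi_s\in\mathbb K_b$ for each bit $s$ of group $j$, and updates
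$$g_j(a)\gets\prod_s\xi_s^{a_s},\qquad \gamma\gets\sum_aq(a)\prod_s\xi_s^{a_s}.$$
If the old equation is true, the correct table passes the check and gives a true equation. If it is false, a table that passes the check is incorrect. The new equation then holds only if a nonzero multilinear polynomial vanishes at $\xi$, which has probability at most $2b/2^{3b}$.

At the end, all equations have the left-hand side of (2), with $x,y$ formed by the elements $\xi_s$. The verifier rejects unless the right-hand sides agree, and otherwise outputs $(x,y,\gamma)$. The error is at most $1/32+O(b)/2^{3b}\le1/10$. The running time is $O(N^{c\eta})$ for an absolute constant $c$, and we take $\eta=\varepsilon/c$. ∎

## 5 Laying the Network on a Tape

**Lemma 5.1.** *There is a three-round protocol whose first labels tell each node whether it is a root and which of its neighbors are its children. The honest prover describes a rooted spanning tree and is always accepted. If the first labels do not describe a rooted spanning tree, the verifier accepts with probability at most $1/4$. The communication is:*

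- *(a) $O(1)$ in the port model;*
- *(b) $O(1)$ in the broadcast model, if completeness is required only on graphs of bounded degree or graphs excluding a fixed minor;*
- *(c) $O(\log\log n)$ in the broadcast model on all graphs.*

Part (a) is from [NPY20], and part (b) follows [GP25a, Lemma 2.3]. Part (c) uses random ranks, a device familiar from conflict-free coloring [PT09].

*Proof.* **The pointer test.** Suppose that each non-root node $v$ has selected a neighbor $p(v)$. Every node draws $\rho_v\in\mathbb F_2^2$, and the prover returns two values $s_v,\rho^*_v\in\mathbb F_2^2$. A non-root checks that $s_v=s_{p(v)}+\rho_v$. A root checks that $\rho^*_v=\rho_v$. Every node checks that its neighbors hold the same $\rho^*$.

If the pointers contain a cycle, acceptance forces the coins on it to sum to zero. If there are two roots, it forces their coins to agree. Each event has probability $1/4$. In the remaining case the pointers form a spanning tree with a unique root, and the prover can always pass.

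**(a)** The prover marks a root and gives each node $v$ its BFS depth $d(v)$ modulo $3$. A non-root $v$ points to its first neighbor $u$ with $d(u)\equiv d(v)-1$, and rejects if there is none. It uses the port bit to inform $u$. The nodes run the pointer test.

**(b)** The prover gives each node its own color and the color of its parent in a BFS tree. A non-root checks that exactly one neighbor has the latter color, and points to it. Parents then recognize their children from the labels, and the nodes run the pointer test.

It remains to find a suitable coloring with $O(1)$ colors. For bounded degree, properly color the square of $G$. For an excluded minor, form two minors of $G$: one contracts each node of odd depth into its parent, and the other does so for non-root nodes of even depth. Both have bounded chromatic number. Color a node by its depth modulo $3$ and its colors in these two minors.

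If another neighbor $u$ of $v$ has the same depth modulo $3$ as $p(v)$, then it has the same depth. In the minor that contracts $v$ into $p(v)$, the nodes $u$ and $p(v)$ lie in distinct adjacent vertices. Hence their colors differ.

**(c)** Run the protocol of (a) without the port bits. Its only purpose now is to certify that there is exactly one root. In addition, the prover gives each node a *rank*, and gives each non-root $v$ a triple $(\lambda_v,q_v,a_v)$. A neighbor $u$ *adopts* the non-root $v$ as a child if
$$d(u)\equiv d(v)-1\pmod 3,\qquad \mathrm{rank}(u)=\lambda_v,\qquad \mathrm{id}(u)\equiv a_v\pmod{q_v}.$$

We first show that short labels can give each non-root exactly one adopter. Let $J=\lceil3\log n\rceil$. Let the rank of each node be the number of heads before the first tail in independent fair coin tosses. Among the neighbors of $v$ in the previous BFS layer, call those of maximum rank its *candidates*.

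Fix $v$ and $\lambda$. The probability that $v$ has more than $J$ candidates, all of rank $\lambda$, is at most $2^{-J}$. Indeed, given the set of these neighbors that reach rank $\lambda$, all of them must toss a tail next. Also, any given rank is at least $J$ with probability $2^{-J}$. Since $n(J+1)2^{-J}<1$, some choice has all ranks below $J$ and at most $J$ candidates per node.

Pick a candidate $p$ of $v$. The product of $|\mathrm{id}(p)-\mathrm{id}(u)|$ over the other candidates $u$ is positive and at most $n^{O(J)}$, so it has $O(\log^2n)$ prime divisors. Some prime $q\le\mathrm{polylog}(n)$ does not divide it. The triple $(\mathrm{rank}(p),q,\mathrm{id}(p)\bmod q)$ has $O(\log\log n)$ bits and makes $p$ the only adopter of $v$.

Two more tests run in parallel with the pointer test.

- Each node draws two fresh bits. The prover gives each non-root a two-bit string, and each of its adopters compares this string with its own bits. If some node has two adopters, this passes with probability at most $1/4$.
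- The root draws a uniform prime $q$ among the first $P$ primes, where $P$ is the least power of two with $P\ge4\log n$. The prover gives $q$ to all nodes, which is checked as for $\rho^*$. It also gives each node $v$ a residue $z_v$. Node $v$ checks that $z_v\equiv1+\sum_{u\text{ child of }v}z_u\pmod q$, and the root checks that its residue is $n\bmod q$.

Suppose there is one root and no node has two adopters. The root has no adopter, so it and its descendants form a tree, say on $n'$ nodes. If $n'<n$, acceptance requires $q\mid n-n'$, which has probability at most $1/4$. ∎

**Remark.** Identifiers are used only in (c), and their uniqueness only for completeness. Anonymous nodes can draw them from $\{1,\dots,n^3\}$ in a preliminary round. So if only labels are counted, as in [GP25a], Theorem 1.2 holds in anonymous networks with completeness error $O(1/n)$.

**The tape.** Given the tree, define the *tour* of a node $v$ as the following sequence: a *home cell* of $v$, up to two *padding cells* of $v$, the tours of its children in port order, and an *exit cell* of $v$. The first label of $v$ specifies its number of padding cells.

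The *tape* is the tour of the root, with cells numbered $0,\dots,N-1$. The prover can obtain any length $2n\le N\le4n$, and no other. Set $A_{uv}=1$ exactly when $u$ and $v$ are the home cells of adjacent nodes. The first labels fix $A$, and $G\in\Pi$ if and only if $A\in L_\Pi$.

In a *tape protocol*, the cells draw coins and receive labels. They know $n$, and whether they are first or last, but not their positions. A check at cell $u$ may use the coins and labels of $u-1$ and $u$. It may also use a sum $\sum_vA_{uv}\beta_v$, where $\beta_v$ is a field element determined by the labels of $v$.

The network simulates a tape protocol with constant overhead. Each node acts for its at most four cells. In the last round the prover repeats the coins and the sums in the labels. The owner of each cell verifies both, since it knows its coins and sees the home cells of all its neighbors. Finally, any two consecutive cells belong to one node, to a node and its child, or to consecutive children of one node. That node performs their check.

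**Finite-state conditions.** Suppose that a condition on $O(1)$ bits per cell is recognized by an automaton with $O(1)$ states that reads the tape from left to right. The prover certifies it by writing the state of the automaton at every cell. This costs $O(1)$ bits and has no error.

## 6 The Nested-Block Protocol

**Lemma 6.1.** *For every small-space property $\Pi$ and every $k\ge1$, there is a tape protocol with $2k+O(1)$ rounds and $O(k+\log^{(k)}n)$ bits per cell, in which the prover speaks first, such that:*

1. *If $A\in L_\Pi$ and $N=2^{\lceil\log 2n\rceil}$, the honest prover is always accepted.*
2. *If $A\notin L_\Pi$ and $2n\le N\le4n$, every prover is accepted with probability at most $1/3$.*

*Proof of Theorems 1.2 and 1.3.* Run Lemmas 5.1 and 6.1 in parallel. If the first labels do not describe a spanning tree, soundness follows from the former, and otherwise from the latter. Parts (a) and (b) of Lemma 5.1 give Theorem 1.3. Part (c) with $k=2$ gives Theorem 1.2. ∎

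We now prove Lemma 6.1. The absolute constants $C$ and $b^*$ used below are fixed in Section 6.4.

### 6.1 The Block Hierarchy

Put $\bar b_0=\lceil\log2n\rceil$ and $\bar b_{i+1}=C\lceil\log\bar b_i\rceil$. Let $\ell\geq 1$ be the least $i$ for which $i=k+1$ or $\bar b_i<b^*$. Define $w(b)=2^{\lfloor b/3\rfloor}$. A pair $(b,b')$ is *admissible* if
$$3b'\le b\qquad\text{and}\qquad w(b')\ge36b^2.$$

In the first round, each cell receives three *frame bits* $\mathtt{start}_i,\mathtt{row}_i,\mathtt{len}_i$ for every level $0\le i<\ell$. Set $\mathtt{start}_\ell=1$ everywhere. Each cell checks that $\mathtt{start}_i\le\mathtt{row}_i\le\mathtt{start}_{i+1}$, and that $\mathtt{start}_0=1$ exactly if it is the first cell.

Cutting the tape before every cell with $\mathtt{start}_i=1$ gives the *$i$-blocks*. The whole tape is the only $0$-block, and the $\ell$-blocks are single cells. We also call the $(i+1)$-blocks the *squares* of level $i$. All level-$i$ data of a square, including its frame bits, are read from its first cell. The bits $\mathtt{row}_i$ cut the sequence of squares into *rows*.

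Level $\ell$ is *regular* with parameter $b_\ell=0$. A level $i<\ell$ is *regular* with parameter $b_i$ if level $i+1$ is regular and the following hold.

- If $i=\ell-1$, then $b_i=\bar b_{\ell-1}$. Otherwise $(b_i,b_{i+1})$ is admissible.
- Every $i$-block has exactly $2^{b_i}$ cells.
- Square number $j$ of each $i$-block has $\mathtt{row}_i=[\,w(b_i)\text{ divides }j\,]$ and $\mathtt{len}_i=[j<b_i]$.

In a regular level $i<\ell$, each row has $w(b_i)$ squares. Each block has at least $w(b_i)$ rows, because $b_{i+1}\le b_i/3$. The honest prover makes all levels regular, with $b_i=\bar b_i$ for $i<\ell$.

### 6.2 Running a Program in Every Block

**Records.** A *record* consists of five binary tracks, called $\mathsf{head}$, $\mathsf{size}$, $\mathsf{talk}$, $\mathsf{claim}$ and $\mathsf{work}$. Fix a universal one-tape machine $U$ whose input is two aligned records, so that its input alphabet is $\{0,1\}^{10}$. It runs the program encoded at the start of the first $\mathsf{head}$ track. Its slowdown is polynomial, with an absolute exponent, and a program need not read its tracks to the end.

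We write a configuration of $U$ along a row, one tape position per square. A halting configuration is its own successor. A configuration whose head would leave the row has no successor.

A *symbol* consists of five record bits and one position of a configuration. It has $h$ bits, where $h$ depends only on $U$. Each square of level $i<\ell$ receives two symbols, $X_i$ and $Y_i$. The record $R(B)$ of an $i$-block $B$ is the one spelled by $X_i$ in its first row.

**Phases.** The interaction proceeds in phases $0,1,\dots,\ell$. Phase $i<\ell$ starts with $t_i$ rounds, numbered from $0$, in each of which every cell receives one bit or draws one bit. The phase ends with the prover sending all symbols $X_i,Y_i$.

Phase $0$ follows the round pattern of $\mathcal V$ from Lemma 4.1, so $t_0=O(1)$. For $1\le i<\ell$ we have $t_i=2$, namely a prover round followed by a verifier round. Phase $\ell$ is described in Section 6.3, as are the programs: $\pi_0$ for level $0$, and a single program $\pi$ for all levels $1\le i<\ell$.

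**Local conditions.** For each $i<\ell$, the cells verify the following.

- **(F1)** The $\mathsf{head}$ track of $R(B)$ starts with a self-delimiting encoding of the program of level $i$, and two bits saying whether $B$ is the first or the last $i$-block of the tape. If $i\ge1$, these are followed by the frame bits and the two symbols that $B$ holds as a square of level $i-1$.
- **(F2)** The $\mathsf{size}$ track of $R(B)$ consists of the bits $\mathtt{len}_i$ of the first row of $B$.
- **(F3)** In the first row of the tape, the $\mathsf{talk}$ bit of $X_i$ in square $a$ is the bit exchanged by the first cell of that square in round $a\bmod t_i$ of phase $i$. In all other rows, $X_i$ and $Y_i$ have the same $\mathsf{talk}$ track.
- **(F4)** In the first row of a block, $X_i$ holds the initial configuration of $U$ on the records in $X_i$ and $Y_i$. In every other row, $X_i$ and $Y_i$ hold the same record, and the configuration in $X_i$ is the successor of the one in $Y_i$. In the last row of a block, the configuration in $X_i$ is accepting.

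These are finite-state conditions. Condition (F1) concerns a prefix of constant length, (F3) needs a counter modulo $t_i$, and the rest compare aligned strings in windows of constant size. The number of states does not grow with $i$.

One more condition is needed, and it is not finite-state.

> **Copy condition at level $i$.** In every row, the string $Y_i$ equals the string $X_i$ of the preceding row of the tape. In the first row of the tape, $Y_i$ is zero.

Write $B^-$ for the $i$-block preceding $B$. If there is none, let $R(B^-)$ be the zero record.

**Observation 6.2.** *Let level $i<\ell$ be regular. If (F1)–(F4) and the copy condition hold, then all records have the same $\mathsf{talk}$ track, and $U$ accepts $(R(B),R(B^-))$ for every $i$-block $B$. Conversely, take records with the prescribed $\mathsf{head}$, $\mathsf{size}$ and $\mathsf{talk}$ tracks, such that $U$ accepts each such pair in fewer than $w(b_i)$ steps. Then some symbols with these records satisfy all the conditions.*

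*Proof.* The record of a block is carried unchanged through its rows. It therefore appears as the record in $Y_i$ in the first row of the next block, and (F3) makes the two $\mathsf{talk}$ tracks equal. By induction on the rows, the configurations in $B$ form the run of $U$ on $(R(B),R(B^-))$, and the last one accepts. Conversely, a run of fewer than $w(b_i)$ steps fits in the rows of a block. ∎

### 6.3 Shrinking the Equation

**Claims.** Let level $i<\ell$ be regular, with $b=b_i$. A *level-$i$ claim* gives each $i$-block $B$ a tuple
$$e_B=(\alpha_B,\beta_B,x,y,\gamma)\in\mathbb K_b^{2b+3},$$
where $x,y\in\mathbb K_b^b$ and $\gamma\in\mathbb K_b$ are the same for all blocks. Let $B(u)$ be the $i$-block containing cell $u$. The claim is *true* if
$$\sum_{u,v}A_{uv}\,\alpha_{B(u)}\beta_{B(v)}\prod_{s<b}x_s^{u_s}y_s^{v_s}=\gamma.\tag{4}$$
The tuple $e_B$ is stored at the start of the $\mathsf{claim}$ track of $R(B)$.

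Put $b'=b_{i+1}$. If $D$ is square number $j$ of $B$, then the bits $u_{b'},\dots,u_{b-1}$ of each cell $u\in D$ are the bits of $j$. Define
$$\alpha_D=\alpha_B\prod_{s=b'}^{b-1}x_s^{j_{s-b'}},\qquad \beta_D=\beta_B\prod_{s=b'}^{b-1}y_s^{j_{s-b'}}.\tag{5}$$
Writing $D(u)$ for the square containing $u$, equation (4) becomes
$$\sum_{u,v}A_{uv}\,\alpha_{D(u)}\beta_{D(v)}\prod_{s<b'}x_s^{u_s}y_s^{v_s}=\gamma.\tag{6}$$

Suppose that $i+1<\ell$. Given $Q\in\mathbb F_2[\tau]$ and $\zeta\in\mathbb K_{b'}$, the *derived claim* is the level-$(i+1)$ claim that gives each $D$ the tuple
$$\Big(\hat\alpha_D(\zeta),\ \hat\beta_D(\zeta),\ (\hat x_s(\zeta))_{s<b'},\ (\hat y_s(\zeta))_{s<b'},\ Q(\zeta)\Big).\tag{7}$$

**Observation 6.3.** *If the level-$i$ claim is true, some $18b^2$-lift $Q$ of $\gamma$ makes the derived claim true for every $\zeta$. If it is false, then for every $18b^2$-lift $Q$ of $\gamma$, the derived claim is true with probability at most $2^{-b'}$ over $\zeta$.*

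*Proof.* The left-hand side of (6) is a polynomial over $\mathbb F_2$ in the values $\alpha_D,\beta_D,x_s,y_s$. Its total degree is at most $2b'+2\le2b$. Since $f(b)<9b$, Observation 2.1 applies with $M=18b^2$. By admissibility, $18b^2/2^{3b'}\le2^{-b'}$. ∎

**The program $\pi_0$.** It reads $b_0$, in unary, from $\mathsf{size}$. It reads a transcript of $\mathcal V$ from $\mathsf{talk}$, where the message of round $a$ occupies the first positions congruent to $a$ modulo $t_0$. It accepts if $\mathcal V$ outputs a triple $(x,y,\gamma)$ and the $\mathsf{claim}$ track starts with $(1,1,x,y,\gamma)$. For this claim, (4) is exactly (2).

**The program $\pi$.** Let $D$ be an $i$-block with $1\le i<\ell$. The program reads $b'=b_i$ from $\mathsf{size}$. From $\mathsf{head}$ it reads the level-$(i-1)$ frame bits of $D$ and the symbols $X=X_{i-1}$, $Y=Y_{i-1}$ of $D$. From $\mathsf{work}$ it reads a tuple
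$$(b,\ j,\ e,\ \varphi,\ \chi,\ \psi).\tag{8}$$
It rejects unless $(b,b')$ is admissible, $0\le j<2^{b-b'}$, $e\in\mathbb K_b^{2b+3}$ and $\varphi,\chi,\psi\in\mathbb K_b$. A superscript minus denotes the corresponding value in $R(D^-)$. Symbols are viewed as elements of $\mathbb K_b$, with their bits as coefficients.

The first $18b^2$ even positions of $\mathsf{talk}$, which come from the prover, are the coefficients of a polynomial $Q$. The first $f(b)+f(b')$ odd positions, which are coins, give $r\in\mathbb K_b$ and $\zeta\in\mathbb K_{b'}$. Admissibility ensures that these positions exist. The program makes four checks.

- **(C1) Position.** If $D$ is first on the tape, then $j=0$. Otherwise $b=b^-$ and $j=(j^-+1)\bmod2^{b-b'}$. If $D$ is last on the tape, then $j=2^{b-b'}-1$. The frame bits satisfy
$$\mathtt{start}_{i-1}=[j=0],\qquad\mathtt{row}_{i-1}=[\,w(b)\text{ divides }j\,],\qquad\mathtt{len}_{i-1}=[j<b].$$
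- **(C2) Fingerprints.** If $w(b)$ divides $j$, then $(\varphi,\chi,\psi)=(X,Y,\varphi^-)$, where $\varphi^-=0$ for the first block of the tape. Otherwise $(\varphi,\chi,\psi)=(r\varphi^-+X,\ r\chi^-+Y,\ \psi^-)$. If $w(b)$ divides $j+1$, then $\chi=\psi$.
- **(C3) Reading the claim.** If $j>0$, then $e=e^-$. If $j$ is less than the bit length of $e$, then bit $j$ of $e$ equals the $\mathsf{claim}$ bit of $X$.
- **(C4) Deriving the next claim.** The polynomial $Q$ is a lift of the last entry of $e$. The $\mathsf{claim}$ track of $R(D)$ starts with the tuple (7), computed from $e$, $j$, $Q$ and $\zeta$.

**The last phase.** In phase $\ell$, set $b=\bar b_{\ell-1}$ and $b'=0$. The first cell draws $r\in\mathbb K_b$. The prover gives each cell $u$, directly in its label, a tuple (8) with this value of $b$, a copy of $r$, and an element $S_u\in\mathbb K_b$.

The cells check that all copies of $r$ equal the drawn value, and they perform (C1)–(C3) themselves. Formula (5) determines $\alpha_u,\beta_u$ from the label of $u$. In place of (C4), the cells check
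$$S_u=S_{u-1}+\alpha_u\sum_vA_{uv}\beta_v,\qquad S_{-1}=0,\qquad S_{N-1}=\gamma,\tag{9}$$
where $\gamma$ is the last entry of $e$ at the last cell.

### 6.4 Correctness

**The constants.** The machine $U$ determines $h$, and $h$ determines $\pi$. The program $\pi$ does not depend on $C$, $b^*$, $i$, $n$ or $\Pi$. On records that pass its checks, it reads $O(b^2)$ positions and does $\mathrm{poly}(b)$ work. Hence $U$ accepts them within $b^{c_0}$ steps, for an absolute integer $c_0\ge8$.

Set $C=3(c_0+1)$. Then for $b\geq2$,
$$w(C\lceil\log b\rceil)>b^{c_0}\ge36b^2.\tag{10}$$
Choose $b^*\ge\max\{h,10\}$ so that every $b\ge b^*$ satisfies
$$3C\lceil\log b\rceil\le b\qquad\text{and}\qquad(2b+3)f(b)\le w(b).\tag{11}$$
Thus the pairs $(\bar b_i,\bar b_{i+1})$ with $i<\ell-1$ are admissible. In a regular level $i<\ell$, symbols embed injectively in $\mathbb K_{b_i}$ and a claim tuple fits in one row.

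Finally, $U$ runs $\pi_0$ in $O(N^{c_1\varepsilon})$ steps for an absolute constant $c_1\ge1$. Take $\varepsilon=1/(4c_1)$, and let $\delta$ be given by Lemma 4.1. Since $w(b_0)\ge N^{1/3}/2$, both this running time and the length of the interleaved transcript are below $w(b_0)$ for large $n$.

**Completeness.** The prover makes all levels regular. In phase $0$ it follows the honest strategy of Lemma 4.1 and obtains a true level-$0$ claim. In each phase $1\le i<\ell$, it first sends the lift from Observation 6.3, so the derived claim is true. After seeing the coins, it fills each record with the correct position, the tuple of the enclosing block, the fingerprints, and the derived tuple.

The copy condition holds at level $i-1$, so these records pass (C1)–(C4). By (10) and Observation 6.2, they extend to valid symbols at level $i$. The last phase is handled in the same way, and (9) holds because the level-$(\ell-1)$ claim is true.

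**Soundness.** Let $A\notin L_\Pi$, and fix a first message that passes the checks of Section 6.1. It determines which levels are regular, and their parameters. A regular level $i<\ell$ has
$$b_i\ge b^*+(\ell-1-i).\tag{12}$$
The *fingerprint* of a row $z_0,\dots,z_{w-1}$ at $r$ is $\sum_az_ar^{w-1-a}$. We define three kinds of bad events.

1. Level $0$ is regular, and $\mathcal V$ outputs a triple satisfying (2) on the bits of phase $0$ selected by (F3). The positions of these bits, and the matrix $A$, are fixed before any coin is drawn. By Lemma 4.1, this event has probability at most $1/10$.

2. For a given $1\le i\le\ell$: level $i-1$ is regular and violates the copy condition, but in the first violation the two strings have equal fingerprints at the point $r$ of phase $i$. Both strings are fixed before $r$ is drawn. The probability is at most $w(b_{i-1})/2^{3b_{i-1}}\le2^{-b_{i-1}}$.

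3. For a given $1\le i<\ell$: level $i-1$ is regular, its records hold a false claim, the polynomial $Q$ of phase $i$ is a lift of its value $\gamma$, and the derived claim is true. The claim and $Q$ are fixed before $\zeta$ is drawn. By Observation 6.3, the probability is at most $2^{-b_i}$.

Here $Q$, $r$ and $\zeta$ are read from the bits actually exchanged, using the parameters of the regular levels. By (12), the total probability of the bad events is at most $1/10+2^{2-b^*}<1/3$, regardless of $\ell$.

Suppose that all cells accept and no bad event occurs. We derive a contradiction in two steps.

*From the cells to the top.* Say that level $i$ *passes* if it is regular and all its blocks satisfy their checks, with the data prescribed by (F1)–(F3) when $i<\ell$. Level $\ell$ passes, because the cells make their checks directly.

Assume that level $i\ge1$ passes. By (C1), all $i$-blocks use the same $b$. Their values $j$ run cyclically through $0,\dots,2^{b-b_i}-1$, starting at the first value and ending at the last. The frame bits agree with these values, so level $i-1$ is regular with $b_{i-1}=b$. In particular, all $i$-blocks use the true point $r$, and the true $Q$ and $\zeta$ if $i<\ell$.

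Consider the last square of any row of level $i-1$. By (C2), its value $\chi$ is the fingerprint of $Y_{i-1}$ in that row. Its value $\psi$ is the fingerprint of $X_{i-1}$ in the preceding row, or zero for the first row. These values are equal. Since no event of the second kind occurred, the copy condition holds at level $i-1$. By Observation 6.2, level $i-1$ passes. By induction, all levels pass.

*From the top to the cells.* The program $\pi_0$ accepts and the first bad event did not occur. So level $0$ holds a false claim.

Assume that level $i-1$ holds a false claim. By (C3), all squares of an $(i-1)$-block $B$ hold the same tuple $e$. By (11), each bit of $e$ is compared with the corresponding bit in the first row of $B$. Hence $e=e_B$.

If $i<\ell$, then (C4) says that $Q$ is a lift of $\gamma$ and that level $i$ holds the derived claim. This claim is false, since no event of the third kind occurred. The induction therefore reaches $i=\ell$. There, (9) gives equation (6) with $b'=0$, which says that the level-$(\ell-1)$ claim is true. This is a contradiction.

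### 6.5 Rounds and Communication

The message that closes one phase is merged with the prover message that opens the next. Phase $0$ takes $O(1)$ rounds and each later phase adds two. Since $\ell\le k+1$, there are $2k+O(1)$ rounds.

Each level $i<\ell$ costs $O(1)$ bits per cell, for its frame bits, exchanged bits, symbols and automaton states. The last phase costs $O(\bar b_{\ell-1}^{\,2})$ bits.

If $\ell\le k$, then $C\log\bar b_{\ell-1}<b^*$, so this cost is constant. Otherwise, choose a constant $C'\geq3$ with $C(\log C'+2)\le C'$. Induction gives $\bar b_i\le C'\log^{(i+1)}n$, and so
$$\bar b_k^{\,2}=O\big((\log^{(k+1)}n)^2\big)=O(\log^{(k)}n).$$
The total is $O(k+\log^{(k)}n)$ bits, which completes the proof of Lemma 6.1. ∎

## 7 Lower Bound

We use two graphs joined by an edge, as in the symmetry bounds of [GS16, KOS18]. Verifier rounds are handled by sampling, in the manner of [New91]. The bound counts only the labels, so it holds for random strings of any length.

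**The instances.** For $z\in\{0,1\}^m$, let $T_z$ be the path $p_0,\dots,p_{2m+2}$, rooted at $p_0$, with a leaf attached to $p_{2j-1+z_j}$ for each $1\le j\le m$. The depths of its branching nodes determine $z$. The two subtrees below a branching node have different sizes, so $T_z$ has no nontrivial rooted automorphism.

Let $G_{z,z'}$ be obtained by joining the roots of $T_z$ and $T_{z'}$. It has $n=6m+6$ nodes. The new edge is the only one that splits the tree into equal halves, so every automorphism preserves it. Hence $G_{z,z'}\in\mathsf{TreeSym}$ if and only if $z=z'$. Use disjoint sets of identifiers for the two halves, with identifiers and ports in each half depending only on its own string.

**Values and summaries.** Fix a protocol with $k\ge1$ verifier rounds in which each node receives $c$ label bits in total. Then $c\ge k$. If the verifier speaks first, prepend an empty prover round.

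At a given point of the protocol, a *left history* $H$ consists of $z$ and all messages exchanged so far with the left half. A *right history* $H'$ is defined likewise. Any pair $(H,H')$ is a partial execution on some $G_{z,z'}$. Let $\mathrm{val}(H,H')$ be the largest acceptance probability that a prover can achieve from there.

An *$(\epsilon,T)$-summary* at this point assigns one of at most $T$ types to each left history, and likewise to each right history. It also provides a matrix $W$ with entries in $[0,1]$ such that, for all $H,H'$,
$$\big|\mathrm{val}(H,H')-W(\mathrm{type}(H),\mathrm{type}(H'))\big|\le\epsilon.$$
Put $s=2c+20$.

**Lemma 7.1.**

1. *Just before the last prover round, there is a $(0,2^{2^s})$-summary.*
2. *An $(\epsilon,T)$-summary just after a prover round gives an $(\epsilon,2^T)$-summary just before it.*
3. *For $\lambda\ge1$ and $0<\eta\le1$, an $(\epsilon,2^\lambda)$-summary just after a verifier round gives an $(\epsilon+2\eta,\,2^{3\lambda^2/\eta^2})$-summary just before it.*

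*Proof.* (1) The *interface* of an execution consists of the labels of the two roots and the two port bits on the middle edge. It has at most $s$ bits. The decisions in one half depend only on its complete history and the interface.

Let the type of $H$ be the set of interfaces for which some choice of final left labels is consistent with the interface and makes the left half accept. Define right types in the same way. The value is $1$ if the two sets intersect, and $0$ otherwise.

(2) Let the new type of $H$ be the set of types that the prover can reach by its next message to the left half, and likewise on the right. The messages to the two halves can be chosen independently. So the maximum of $W$ over the product of the two sets is within $\epsilon$ of the value.

(3) Let $T=2^\lambda$. The new coins of the left half induce a distribution $\mu_H$ on the left types, and those of the right half induce $\mu_{H'}$. The coins are independent, so the value is within $\epsilon$ of the expectation of $W$ under $\mu_H\times\mu_{H'}$.

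Draw $q=\lceil\eta^{-2}\ln(2T)\rceil\le3\lambda/\eta^2$ samples from $\mu_H$. By Hoeffding's inequality, the sample mean of a fixed column of $W$ differs from its expectation by more than $\eta$ with probability at most $2e^{-2q\eta^2}<1/T$. Hence some list of $q$ types is accurate for all columns at once. Let such a list be the new type of $H$, and treat right histories symmetrically.

Replacing the two distributions by their lists, one after the other, changes the expectation by at most $2\eta$. There are at most $T^q$ lists. ∎

*Proof of Theorem 1.4.* Take $\eta=1/(20k)$. Since $s\ge\max\{k,22\}$, we have $3/\eta^2=1200k^2\le2^s$. Define $a_0=s$ and $a_{j+1}=2^{3a_j}$.

Apply Lemma 7.1 backwards in time. We claim that just before the $j$-th verifier round from the end, there is a $(2j\eta,2^{a_j})$-summary. Indeed, part (1) for $j=1$, or part (2) for $j>1$, gives a summary just after that round with $\lambda=2^{a_{j-1}}$. Part (3) then gives one in which the logarithm of the number of types is at most $2^s\cdot2^{2a_{j-1}}\le a_j$.

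In particular, there is a $(1/10,2^{a_k})$-summary just after the first prover round. For each $z$, let $(H_z,H'_z)$ be the histories produced by the honest first message on $G_{z,z}$. Then $\mathrm{val}(H_z,H'_z)\ge2/3$. If $H_z$ and $H_{z'}$ had the same type for some $z'\ne z$, we would have
$$\mathrm{val}(H_{z'},H'_z)\ge\frac23-\frac2{10}>\frac13.$$
This contradicts soundness on $G_{z',z}$. So there are at least $2^m$ left types, and $m\le a_k$.

Now $n\le12m\le12a_k$, and $12a_{j+1}\le2^{12a_j}$ for all $j$. Taking logarithms $k$ times gives $\log^{(k)}n\le12s=O(c)$. Together with $c\ge k$, this proves $c=\Omega(k+\log^{(k)}n)$.

Finally, $k+\log^{(k)}n\ge\log^*n$ for every $k$. A protocol with no verifier round is covered by adding a dummy exchange. ∎

If neighbors may exchange $g$-bit messages, as in [CFP19], the interface grows by $2g$ bits. The same proof then gives the bound for $c+g$.
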